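\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\algrenewcommand{\algorithmicrequire}{\textbf{Input}}
\algrenewcommand{\algorithmicensure}{\textbf{Output}}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{A Quasi-Polynomial Arithmetic Algorithm for \\ Systems of Convex Polynomial Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

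\begin{abstract}
We study the problem of deciding exactly whether finitely many convex polynomial inequalities have a common real solution. We give a deterministic algorithm that uses $N^{O(\log N)}$ arithmetic operations and comparisons, where $N$ is the length of the dense input. The dimension, the degree, and the number of inequalities are unrestricted, and neither boundedness nor strict feasibility is assumed. Hence the problem is decidable in quasi-polynomial time with a PosSLP oracle. We first develop a Newton-type method, based on Euler vector fields, that finds a point where one slack dominates all violations. We then use such points to exclude every possible vector of dual multipliers. Both stages depend only doubly logarithmically on the range of the numbers involved.
\end{abstract}

\section{Introduction}
\subsection{Basic concepts}

Let $f_1,\ldots,f_m\in\Z[x_1,\ldots,x_n]$ be convex on $\R^n$ and of degree at most $D$, where $D\ge2$. The system
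\begin{equation}\label{eq:system}
f_1(x)\le0,\quad\ldots,\quad f_m(x)\le0
\end{equation}
is feasible if it has a solution in $\R^n$. Each polynomial is given by all its $\nu=\binom{n+D}{n}$ coefficients in binary. The total input length is $N$, so $m,n,D,\nu\le N$. Convexity is a promise, since recognizing it is NP-hard for quartics~\cite{AOPT}. A convex polynomial that is bounded below on a nonempty set of the form~\eqref{eq:system} attains its infimum there~\cite{BK}. Comparing the optimal value of a convex polynomial program with a rational number is therefore a feasibility question.

Linear inequalities together with one convex quadratic inequality can be decided in polynomial time~\cite{KTK}. The same is true for a fixed number of quadratic inequalities, even without convexity~\cite{Barvinok,GP}. Slot, Steurer, and Wiedmer~\cite{SSW} showed that a convex polynomial can be approximately minimized over a polyhedron in polynomial time. For linear inequalities alone, OpenAI~\cite{OpenAI} recently gave a strongly polynomial algorithm.

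Systems with many nonlinear inequalities behave differently. Every solution of Khachiyan's system $x_1\ge2$, $x_{i+1}\ge x_i^2$ has a doubly exponential coordinate; see~\cite{PT}. Similarly, an infeasible system may miss feasibility by a doubly exponentially small amount. The ellipsoid method~\cite{GLS} is polynomial in the logarithms of the radius and the inverse accuracy, so it gives only an exponential bound. The general decision procedures of real algebraic geometry use $(mD)^{O(n)}$ operations~\cite{Renegar,BPR}. Meiburg~\cite{Meiburg} placed the existential theory of the reals in the counting hierarchy.

The case $D=2$ is a special case of semidefinite feasibility. Ramana~\cite{Ramana} showed that the latter problem lies in $\mathrm{NP}\cap\mathrm{coNP}$ over the reals, and Porkolab and Khachiyan~\cite{PK} solved it in polynomial time when the number of variables or the matrix order is fixed. Tarasov and Vyalyi~\cite{TV} reduced the comparison of numbers given by arithmetic circuits to it. This comparison problem is now known as PosSLP: decide whether a straight-line program over $\{1,+,-,\times\}$ computes a positive integer. Allender, B\"urgisser, Kjeldgaard-Pedersen, and Miltersen~\cite{ABKM} showed that a PosSLP oracle captures unit-cost arithmetic. To our knowledge, no subexponential bound on the number of arithmetic operations has been published for~\eqref{eq:system}, even when $D=2$.

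\subsection{Main result}

An operation is an exact addition, subtraction, multiplication, division, or comparison of rational numbers, or one step of a Turing machine. There is no rounding instruction, and the length of intermediate numbers is not restricted.

\begin{theorem}\label{thm:main}
Feasibility of~\eqref{eq:system} can be decided deterministically in
$$
N^{O(\log(m+1))}\,D^{O(\min\{n,D\})}\le N^{O(\log N)}
$$
operations. Consequently, it is decidable in time $N^{O(\log N)}$ with a PosSLP oracle.
\end{theorem}

\begin{corollary}\label{cor:point}
If~\eqref{eq:system} is feasible and $E\ge1$ is an integer, a point $x$ with $\max_jf_j(x)\le2^{-E}$ can be computed in $(N+\log E)^{O(\log N)}$ operations.
\end{corollary}

The bound in Theorem~\ref{thm:main} is polynomial when $D$ and $m$ are fixed. We do not obtain a polynomial bound in general, and the theorem does not cover general semidefinite programs. Removing the oracle would give a quasi-polynomial algorithm for the square-root-sum problem, because $\sum_i\sqrt{a_i}\ge b$ holds exactly when the system $x_i^2\le a_i$, $\sum_ix_i\ge b$ is feasible.

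\subsection{Main ideas of the proof}

After a small perturbation, an infeasible system has positive multipliers $\lambda_j$ such that $\sum_j\lambda_jf_j$ is positive everywhere. The multipliers may be doubly exponential, but their binary exponents are short integers. Suppose that we guess exponents $p_j$ and find a point where the slack of $2^{p_i}f_i$ is much larger than the violation of every $2^{p_j}f_j$. Then $i$ cannot maximize $\lambda_j2^{-p_j}$. We call such a point deep. A similar deduction underlies Chubanov's rescaling method for linear inequalities~\cite{Chubanov}.

To find a deep point, we drive all the weighted polynomials towards zero simultaneously. The approximate common zero may be singular, in which case Newton's method is slow. Convexity, however, makes the logarithmic volume of the level bodies almost concave as a function of the logarithm of the level. Where this function is almost linear, the polynomials are close to weighted homogeneous ones, and so they almost satisfy Euler's identity. We fit an affine vector field to this identity by linear least squares and move to its zero. The step needs no knowledge of the weights or of the coordinates in which they act. It extends Schr\"oder's correction for multiple roots~\cite{Schroeder}; the connection between Euler fields and weighted homogeneity is classical~\cite{Saito}.

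Each deep point excludes only one index. We amplify this information by a recursion of depth about $\log m$. A call of height $h$ returns an index that is strictly exceeded by at least $2^h$ others. At the top level no such index exists, so no multiplier vector survives. The recursion uses weighted experts and a convex price potential, as in the extremal-price market of OpenAI~\cite{OpenAI}; see the accounts in~\cite{Fearnley,LXF}. Recursive improvement of feedback appeared earlier in work of Soleymani and Farina~\cite{SF}. The extremal-price search needs correct signs at both the largest and the smallest errors in order to locate a vector. We have no information about the smallest errors, so we use a different recursion with unequal odds.

Section~\ref{sec:prelim} collects estimates for convex polynomials. Section~\ref{sec:deep} computes deep points. Section~\ref{sec:general} develops the search and proves Theorem~\ref{thm:main}. We write $\log$ for the binary logarithm, $|\cdot|$ for the Euclidean norm, and $\B$ for the closed unit ball.

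\section{Preliminaries}\label{sec:prelim}
\subsection{Polynomials and constants}

The symbol $\kappa$ denotes a number $2^{\poly(m,\nu)}\ge1$, where the polynomial is universal. Its value may change between occurrences. It never depends on the coefficients of the input or on the number of iterations performed. For a polynomial or a tuple of polynomials $H$, let $\norm H$ be the Euclidean norm of the vector of all coefficients.

\begin{lemma}\label{lem:norms}
Let $H$ be a tuple of at most $m$ polynomials of degree at most $D$ in at most $n$ variables. Then $\norm H$ and $\sup_{z\in\B}|H(z)|_\infty$ agree within a factor $\kappa$. If $\phi$ is an affine map whose coefficients have absolute value at most $\lambda\ge1$, then $\norm{H\circ\phi}\le\kappa\lambda^D\norm H$.
\end{lemma}
\begin{proof}
The coefficients are recovered from the values on the grid $\{0,1/(nD),\ldots,1/n\}^n\subseteq\B$ by Lagrange interpolation in one variable at a time. Each variable costs a factor $(nD)^{O(D)}$. The other two bounds follow by expanding monomials.
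\end{proof}

\subsection{Level bodies}

Fix a tuple $g=(g_1,\ldots,g_m)$ of convex polynomials of degree at most $D$. For $x\in\R^n$ and $M>0$, put $P_x(h)=g(x+h)-g(x)$ and
$$
K_x(M)=\{h\in\R^n: P_x(h)\le M\one,\ P_x(-h)\le M\one\}.
$$
This is a translated Macbeath region~\cite{Macbeath} of a sublevel set. It is closed, convex, symmetric, and a neighborhood of the origin. Convexity gives $P_x(h)+P_x(-h)\ge0$, so $|P_x(h)|_\infty\le M$ on $K_x(M)$.

\begin{lemma}\label{lem:bodies}
Let $\lambda\ge1$.
\begin{enumerate}
\item[(a)] $K_x(M)\subseteq K_x(\lambda M)\subseteq\lambda K_x(M)$.
\item[(b)] If $h\in\lambda K_x(M)$, then $|P_x(h)|_\infty\le\kappa\lambda^DM$.
\item[(c)] If $|P_x(th)|_\infty\le\lambda M$ for $0\le t\le1$, then $h\in\kappa\lambda K_x(M)$.
\item[(d)] If $x'-x\in\kappa K_x(M)$, then $K_x(M)\subseteq\kappa K_{x'}(M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from $P_x(h/\lambda)\le P_x(h)/\lambda$. For (b), apply Lemma~\ref{lem:norms} to $t\mapsto P_x(th/\lambda)$, which is bounded by $M$ on $[-1,1]$. For (c), the same lemma bounds $|P_x(\pm h)|_\infty$ by $\kappa\lambda M$, and (a) applies. For (d), let $h\in K_x(M)$ and $0\le t\le1$. By (b), both terms of
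$$
P_{x'}(th)=P_x(x'-x+th)-P_x(x'-x)
$$
are bounded by $\kappa M$. Now use (c).
\end{proof}

Any two ellipsoids centered at the origin can be written as $T\diag(a)\B$ and $T\diag(b)\B$ with a common invertible matrix $T$ and positive vectors $a,b$. Powers and products of vectors are taken coordinatewise, except that $a^\alpha=\prod_ia_i^{\alpha_i}$ for a multi-index $\alpha$.

\begin{lemma}\label{lem:interpolation}
Suppose that $T\diag(a)\B\subseteq K_x(M_0)$ and $T\diag(b)\B\subseteq K_x(M_1)$. Write $P_x(Tu)=\sum_\alpha c_\alpha u^\alpha$ with $c_\alpha\in\R^m$. Then $|c_\alpha|a^\alpha\le\kappa M_0$ and $|c_\alpha|b^\alpha\le\kappa M_1$. Moreover, for $0\le\theta\le1$,
$$
T\diag(a^{1-\theta}b^\theta)\B\subseteq\kappa K_x(M_0^{1-\theta}M_1^\theta).
$$
\end{lemma}
\begin{proof}
The coefficient bounds follow from Lemma~\ref{lem:norms}. Their weighted geometric mean bounds $P_x$ by $\kappa M_0^{1-\theta}M_1^\theta$ on the displayed ellipsoid. Apply Lemma~\ref{lem:bodies}(a).
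\end{proof}

\subsection{Convex minimization at a bounded scale}\label{sec:local}

Let $\varphi:\R^n\to\R$ be convex and given by an oracle for rational approximations of its values. For $\rho\ge1$ and $0<\epsilon\le1$, the ellipsoid method finds $z$ with $\varphi(z)\le\min_{\rho\B}\varphi+\epsilon$ in oracle-polynomial time~\cite[Theorem~(4.3.13)]{GLS}. We denote this routine by $\textsc{Minimize}(\varphi,\rho,\epsilon)$.

We use it only when $\rho,1/\epsilon\le\kappa$ and $\varphi$ is a maximum of at most $m+1$ convex polynomials of norm at most $\kappa$. At a rational point, such a function is evaluated exactly, and bisection then gives the requested approximation. Each call therefore takes $\poly(m,\nu)$ operations, however long the exact coefficients are.

\section{Deep points}\label{sec:deep}

A pair $(y,i)\in\R^n\times[m]$ is \emph{deep} for $g$ if
$$
g_i(y)<0\qquad\text{and}\qquad g_j(y)\le\frac{|g_i(y)|}{2m}\quad\text{for all }j.
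$$
Let $L\ge1$ be an integer and $\Lambda=2^L$. A tuple $g$ of convex polynomials is \emph{$\Lambda$-bounded} if its coefficients have absolute value at most $\Lambda$ and $g_j(x)-|x|^2/\Lambda$ is convex for at least one $j$. Its level bodies are then compact. Put
$$
\gamma=D^{-\min\{n,D\}}.
$$

\begin{theorem}\label{thm:deep}
Given $L$ and a $\Lambda$-bounded tuple $g$, a deterministic algorithm returns a deep pair or reports failure after $\poly(m,\nu,1/\gamma,\log L)$ operations. It does not fail if some $x^*$ satisfies $g(x^*)\le-\Lambda^{-1}\one$.
\end{theorem}

\subsection{Description of the deep-point algorithm}

The algorithm keeps a point $x$ and a level $M$ with $|g(x)|_\infty\le M$ and $\mu\le M\le\Lambda$, where $\mu=1/(10m\Lambda)$. Each round begins with a call to \textsc{Frame}, supplied by Lemma~\ref{lem:frame}. It returns an invertible matrix $A$ such that
\begin{equation}\label{eq:frame}
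A\B\subseteq\kappa K_x(M),\qquad K_x(M)\subseteq\kappa A\B.
\end{equation}
The rest of the round works with $G(z)=g(x+Az)/M$. We have $|G(0)|_\infty\le1$, and $\norm G\le\kappa$ by Lemmas~\ref{lem:norms} and~\ref{lem:bodies}(b). By Lemma~\ref{lem:bodies}(c), we can fix in advance a radius $\rho=2^{\poly(m,\nu)}$ such that
\begin{equation}\label{eq:rho}
|G(tz)|_\infty\le5m\ \text{ for all }0\le t\le1\quad\Longrightarrow\quad|z|\le\rho.
\end{equation}

For an affine vector field $X(z)=Wz+b$, define its residual by
$$
\res(X)=\bigl(X\cdot\nabla G_j-G_j\bigr)_{j\in[m]}.
$$
This tuple of polynomials depends affinely on $(W,b)$. The routine $\textsc{EulerStep}(G)$ computes any field $X$ minimizing $\norm{\res(X)}$. It returns the zero of $X$ of least norm, or the origin if $X$ has no zero. Both computations reduce to Gaussian elimination. The round limit $t_{\max}$ in Algorithm~\ref{alg:deep} is chosen in Section~\ref{sec:termination}.

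\begin{algorithm}[H]
\caption{Finding a deep pair}\label{alg:deep}
\small
\begin{algorithmic}[1]
\Require An integer $L$ and a $\Lambda$-bounded tuple $g$, where $\Lambda=2^L$
\Ensure A deep pair, or failure
\State $x\gets0$ and $M\gets\Lambda$
\For{$t_{\max}$ rounds}
  \State $A\gets\Call{Frame}{g,x,M}$ and $G(z)\gets g(x+Az)/M$
  \For{$i=1,\ldots,m$}
    \State $z_i\gets\Call{Minimize}{\max\{G_1-1,\ldots,G_m-1,G_i+5m\},\rho,1}$
  \EndFor
  \State $z_0\gets\Call{Minimize}{\max_jG_j,\rho,1/(4m)}$
  \State If $(x+Az_l,i)$ is deep for some $0\le l\le m$ and $i\in[m]$, \Return this pair
  \State $z_{\mathrm E}\gets\Call{EulerStep}{G}$
  \State Choose $z\in\{z_0,z_{\mathrm E}\}$ minimizing $|G(z)|_\infty$
  \State $x\gets x+Az$ and $M'\gets\max\{\mu,|g(x)|_\infty\}$
  \State If $M'>M/2$, \Return failure; otherwise set $M\gets M'$
\EndFor
\State \Return failure
\end{algorithmic}
\end{algorithm}

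\subsection{Correctness of one round}

Call a round \emph{open} if it does not return a deep pair. In an open round, the whole relaxed feasible set is close to the current point.

\begin{lemma}\label{lem:open}
In an open round, every $z$ with $G(z)\le\one$ satisfies $|z|\le\rho$ and $|G(z)|_\infty\le5m$. If, in addition, $g(x^*)\le-\Lambda^{-1}\one$, then
$$
x^*-x\in\rho A\B,\qquad|g(x^*)|_\infty\le5mM,\qquad M\ge2\mu,\qquad M'\le M/2.
$$
\end{lemma}
\begin{proof}
By convexity, $G\le\one$ on the segment from $0$ to $z$. Suppose that $\min_jG_j$ reaches $-5m$ on this segment, first at $z'$ and with index $i$. Then $|z'|\le\rho$ by~\eqref{eq:rho}, and the objective defining $z_i$ is at most zero at $z'$. Hence $G(z_i)\le2\cdot\one$ and $G_i(z_i)\le-4m$. The pair $(x+Az_i,i)$ is deep, contrary to assumption. Thus $|G|_\infty\le5m$ on the whole segment, and~\eqref{eq:rho} proves the first assertion.

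Apply it to $z^*=A^{-1}(x^*-x)$. This gives the first two displayed claims. The third follows from $|g(x^*)|_\infty\ge1/\Lambda$. Since $z^*\in\rho\B$, we have $\max_jG_j(z_0)\le1/(4m)$. An index with $G_i(z_0)\le-1/2$ would give a deep pair. Therefore $|G(z_0)|_\infty\le1/2$, which proves the last claim.
\end{proof}

The next lemma shows that every field with a small residual has a useful zero. It requires neither uniqueness of the field nor a bound on its coefficients.

\begin{lemma}\label{lem:euler}
There is $\kappa_0=2^{\poly(m,\nu)}$ with the following property. If, in an open round, some affine field has residual of norm at most $\epsilon\le1/\kappa_0$, then $|G(z_{\mathrm E})|_\infty\le\kappa_0\epsilon$.
\end{lemma}
\begin{proof}
The computed field $X$ also has residual of norm at most $\epsilon$. By Lemma~\ref{lem:norms}, we can choose $\kappa_0$ so that $|\res(X)|_\infty\le\kappa_0\epsilon\le1$ on $2\rho\B$. Consider the solution of the linear differential equation $\dot z=-X(z)$ with $z(0)=0$. Along it,
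$$
\frac{d}{dt}G(z(t))=-G(z(t))-\res(X)(z(t)).
$$
As long as the trajectory stays in $2\rho\B$, this gives $|G(z(t))|_\infty\le e^{-t}+(1-e^{-t})=1$. Lemma~\ref{lem:open} then gives $|z(t)|\le\rho$. By continuity, the trajectory never leaves $\rho\B$.

The averages $\bar z(t)=t^{-1}\int_0^tz(\tau)\,d\tau$ also lie in $\rho\B$. Since $X$ is affine, $X(\bar z(t))=-z(t)/t$, which tends to zero. Any limit point of the averages is a zero of $X$ in $\rho\B$. Hence $z_{\mathrm E}\in\rho\B$ and $G(z_{\mathrm E})=-\res(X)(z_{\mathrm E})$.
\end{proof}

\subsection{Auxiliary frame computation}

The body $K_x(M)$ can have aspect ratio exponential in $L$, so a standard rounding algorithm would take too long. We instead enlarge an inner ellipsoid by an iteration that contracts the logarithm of its error. A contraction of this kind is used to compute Lewis weights~\cite{CP}.

\begin{lemma}\label{lem:frame}
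Let $g$ be $\Lambda$-bounded, $|g(x)|_\infty\le M$, and $\mu\le M\le\Lambda$. A matrix satisfying~\eqref{eq:frame} can be computed in $\poly(m,\nu,\log L)$ operations.
\end{lemma}
\begin{proof}
Write $K=K_x(M)$. The strongly convex component of $g$ gives $|x|\le\kappa\Lambda^2$ and $K\subseteq\Lambda\B$. Thus $\norm{P_x}\le\kappa\Lambda^{2D+1}$. For a suitable integer $\ell=O(DL)+\poly(m,\nu)$ we therefore have $2^{-\ell}\B\subseteq K\subseteq2^\ell\B$.

Start with $A=2^{-\ell}I$. At every moment, $H(z)$ denotes $P_x(Az)/M$ for the current $A$. One iteration has three steps.
\begin{enumerate}
\item Divide $A$ by $\max\{1,\norm H^2\}$. Since $H(0)=0$, we now have $\norm H\le1$.
\item Let $Q$ be the matrix of the quadratic form $h\mapsto\norm{\partial_hH}^2$, where $\partial_h$ is the directional derivative. It is positive definite by strong convexity. Compute $S$ with $S^\top QS=\diag(\Delta)$ by symmetric Gaussian elimination, always pivoting on a largest diagonal entry. The unit triangular factor has entries of absolute value at most one, so $S$ and $S^{-1}$ have norm at most $\kappa$.
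\item Let $r_i$ be the largest number in $\{1,2,4,\ldots,2^{2\ell}\}$ with $r_i^{2D}\Delta_i\le1$, or $r_i=1$ if there is none. Replace $A$ by $AS\diag(r)$.
\end{enumerate}
Each $r_i$ is found by binary search on its exponent and repeated squaring.

We first show that $\norm H\le\kappa$ at the start of every iteration. This holds initially because $A\B\subseteq K$. After step 2, let $c_\alpha$ be a coefficient of $H(Sz)$. The $i$th partial derivative of this tuple has norm at most $\kappa\sqrt{\Delta_i}$. Hence $|c_\alpha|\le\kappa\min\{1,\sqrt{\Delta_i}\}$ whenever $\alpha_i>0$. Among these indices choose one with largest $r_i$. The new coefficient has norm $|c_\alpha|r^\alpha\le|c_\alpha|r_i^D\le\kappa$. This constant does not accumulate, because step 1 restores $\norm H\le1$. Lemma~\ref{lem:bodies}(a) now gives the first inclusion in~\eqref{eq:frame}, both after step 1 and after step 3.

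Next, suppose that an iteration starts with $K\subseteq\lambda A\B$, where $1\le\lambda\le2^{2\ell}$. Consider $A$ and $H$ after step 1, and let $ASh\in K$. Then $|h|\le\kappa\lambda$. By Lemma~\ref{lem:bodies}(b), $H(z+tSh)$ is bounded by $\kappa$ for $z\in\B$ and $|t|\le1$. Applying Lemma~\ref{lem:norms} first in $t$ and then in $z$ gives
$$
\sum_i\Delta_ih_i^2=\norm{\partial_{Sh}H}^2\le\kappa.
$$
If $r_i<2^{2\ell}$, then $(2r_i)^{2D}\Delta_i>1$, so $|h_i|\le\kappa r_i^D$. If $r_i=2^{2\ell}$, the same bound follows from $|h|\le\kappa\lambda$. In both cases,
$$
|h_i|/r_i\le\kappa|h_i|^{1-1/D}\le\kappa\lambda^{1-1/D}.
$$
The iteration thus replaces $\lambda$ by $\kappa_1\lambda^{1-1/D}$, where $\kappa_1=2^{\poly(m,\nu)}$ is independent of $\ell$. Take $\ell$ large enough that $\kappa_1^D\le2^{2\ell}$. Starting from $\lambda=2^{2\ell}$, the bound $\lambda\le2^{2\ell}$ then persists. After $O(D\log(2\ell))$ iterations we have $\lambda\le2\kappa_1^D$.
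\end{proof}

\subsection{Termination and running time}\label{sec:termination}

Fix $x^*$ with $g(x^*)\le-\Lambda^{-1}\one$. It is used only in the analysis. Define
$$
K(s)=K_{x^*}(2^s),\qquad V(s)=\log\vol K(s),\qquad s^*=\log|g(x^*)|_\infty\ge-L,
$$
and put $\eta=\gamma/(4D^2)$. By John's theorem, $K(s)$ contains an ellipsoid $E_s$, centered at the origin, with $K(s)\subseteq\sqrt nE_s$. The Euler step makes long progress wherever $V$ is almost linear.

\begin{lemma}\label{lem:long}
There is $\delta_0=\poly(m,\nu)/\gamma$ with the following property. Suppose that an open round has level $M=2^s$, that $\delta_0\le\delta\le s-s^*$, and that
\begin{equation}\label{eq:flat}
V(s)\le\tfrac12\bigl(V(s-\delta)+V(s+\delta)\bigr)+\eta\delta.
\end{equation}
Then $M'\le\max\{\mu,2^{-\gamma\delta/8}M\}$.
\end{lemma}
\begin{proof}
Choose an invertible $T$ and $w\in\R^n$ with $E_{s\pm\delta}=T\diag(2^{\pm\delta w})\B$. Write
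$$
H(u)=g(x^*+Tu)/M=\sum_\alpha c_\alpha u^\alpha.
$$
Then $|c_0|_\infty=2^{s^*-s}\le2^{-\delta}$. Lemma~\ref{lem:interpolation} gives $T\B\subseteq\kappa K(s)$ and
\begin{equation}\label{eq:coefficients}
|c_\alpha|\le\kappa\,2^{-\delta|\langle\alpha,w\rangle-1|}\qquad(\alpha\ne0).
\end{equation}
The volume of $T\B$ is the geometric mean of the volumes of $E_{s-\delta}$ and $E_{s+\delta}$. By~\eqref{eq:flat}, the convex body $T^{-1}K(s)$ has volume at most $\kappa2^{\eta\delta}$. It also contains $\kappa^{-1}\B$. The convex hull of this ball and a point of norm $r$ has volume at least $r/\kappa$. Consequently,
\begin{equation}\label{eq:radius}
K(s)\subseteq rT\B\qquad\text{with}\quad r=\kappa2^{\eta\delta}.
\end{equation}

We next show that each weight $w_i$ is close to the reciprocal of an integer. By~\eqref{eq:radius}, the vector $2rTe_i$ is not in $K(s)$. Hence some $k_i\in\{1,\ldots,D\}$ satisfies $|c_{k_ie_i}|(2r)^{k_i}>1/D$. Comparison with~\eqref{eq:coefficients} yields
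$$
|k_iw_i-1|\le D\eta+(\log\kappa)/\delta\le2D\eta
$$
when $\delta_0$ is large enough. Put $\bar w_i=1/k_i$. Every monomial of degree at most $D$ then satisfies
$$
|\langle\alpha,w-\bar w\rangle|\le2D^2\eta=\gamma/2.
$$
Such a monomial involves at most $\min\{n,D\}$ variables, so $\langle\alpha,\bar w\rangle$ is a fraction with denominator at most $1/\gamma$. If this fraction differs from one, it differs by at least $\gamma$. In that case $|c_\alpha|\le\kappa2^{-\gamma\delta/2}$, by~\eqref{eq:coefficients} or by the bound on $c_0$. It follows that
\begin{equation}\label{eq:identity}
\sum_i\bar w_iu_i\,\partial_iH-H=\sum_\alpha\bigl(\langle\alpha,\bar w\rangle-1\bigr)c_\alpha u^\alpha
\end{equation}
has norm at most $\kappa2^{-\gamma\delta/2}$.

It remains to pass to the coordinates of the algorithm. We have $G=H\circ\phi$ for the affine map $\phi(z)=T^{-1}(x-x^*+Az)$. Lemma~\ref{lem:open} gives $x^*-x\in\rho A\B$, so Lemma~\ref{lem:bodies}(d) and~\eqref{eq:frame} give $A\B\subseteq\kappa K(s)$. By~\eqref{eq:radius}, the coefficients of $\phi$ are bounded by $\kappa2^{\eta\delta}$. The residual of the affine field
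$$
X^*(z)=A^{-1}T\diag(\bar w)\,\phi(z)
$$
is the composition of~\eqref{eq:identity} with $\phi$. By Lemma~\ref{lem:norms}, its norm is at most $\kappa2^{(D\eta-\gamma/2)\delta}\le\kappa2^{-\gamma\delta/4}$. For $\delta_0$ large enough, Lemma~\ref{lem:euler} gives $|G(z_{\mathrm E})|_\infty\le2^{-\gamma\delta/8}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deep}]
On every $\Lambda$-bounded input, the invariants $|g(x)|_\infty\le M$ and $\mu\le M\le\Lambda$ hold at the start of each round. A round costs $\poly(m,\nu,\log L)$ operations by Lemma~\ref{lem:frame} and Section~\ref{sec:local}. A returned pair has been checked to be deep.

Suppose that $x^*$ exists. By Lemma~\ref{lem:open}, every open round decreases $s=\log M$ by at least one and satisfies $s\ge s^*-\log(5m)$. In particular, failure can only come from the round limit. There are $O(\log(2m))$ open rounds with $s\le s^*$. We count those with $s^*<s\le L$.

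The function $V$ is nondecreasing and $n$-Lipschitz by Lemma~\ref{lem:bodies}(a). Applying Lemma~\ref{lem:interpolation} to $E_{s_0}$ and $E_{s_1}$ gives
$$
V\bigl((1-\theta)s_0+\theta s_1\bigr)\ge(1-\theta)V(s_0)+\theta V(s_1)-\log\kappa.
$$
The least concave majorant $\overline V$ of $V$ on $[s^*,L]$ therefore satisfies $V\le\overline V\le V+\log\kappa$. Its slopes are nonincreasing and lie in $[0,n]$. Divide $[s^*,L]$ into at most $n/\eta+1$ intervals such that the slope varies by at most $\eta$ in the interior of each.

Let $[a,b]$ be one of these intervals, and put $\delta=\min\{s-a,b-s\}$ for $s\in[a,b]$. Then
$$
V(s)-\tfrac12\bigl(V(s-\delta)+V(s+\delta)\bigr)\le\eta\delta/2+\log\kappa.
$$
After enlarging $\delta_0$, this implies~\eqref{eq:flat} whenever $\delta\ge\delta_0$. At most $2\delta_0+2$ open rounds in the interval have $\delta<\delta_0$. Each other open round decreases $s$ by at least $\gamma\delta/8$ or reaches $M=\mu$. In the latter case, the next round returns a deep pair by Lemma~\ref{lem:open}. In the former case, $b-s$ grows by a factor of at least $1+\gamma/8$ if $s$ is in the upper half of the interval, and $s-a$ is multiplied by at most $1-\gamma/8$ otherwise.

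Since $b-a\le2L$, the total number of open rounds is
$$
O\bigl(\log(2m)+(n/\eta)(\delta_0+\gamma^{-1}\log(2L))\bigr)=\poly(m,\nu,1/\gamma,\log L).
$$
Choose $t_{\max}$ to exceed this bound by one.
\end{proof}

\section{General systems}\label{sec:general}

We now return to~\eqref{eq:system}. Infeasibility will be witnessed by multipliers with short exponents, and deep points will be used to rule out all such witnesses.

\subsection{Preliminary results and basic lemmas}
\subsubsection{Multipliers with short exponents}

We use the following consequence of quantifier elimination~\cite[Theorem~14.16]{BPR}. Suppose that a subset of the real line is defined by an existential formula with $n$ quantified variables, whose integer polynomials have degree at most $D$ and coefficients of at most $\tau$ bits. Then it is also defined by univariate integer polynomials with coefficients of $\tau D^{O(n)}$ bits. By Cauchy's root bound, each nonzero boundary point $t$ of the set satisfies $\bigl|\log|t|\bigr|\le\tau D^{O(n)}$.

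\begin{lemma}\label{lem:alternative}
Given an integer $E\ge1$, one can compute in polynomial time positive integers $\ell_1,\ell_2,R\le(N+E)D^{O(n)}$, with $\ell_2>E$, such that the following holds. Put
$$
\varepsilon=2^{-\ell_2},\qquad f_0(x)=|x|^2-2^{\ell_1},\qquad F_j=f_j-\varepsilon\quad(0\le j\le m).
$$
\begin{enumerate}
\item[(a)] If~\eqref{eq:system} is feasible, then $F(x^*)\le-\varepsilon\one$ for some $x^*$.
\item[(b)] Every $x$ satisfies $\sum_jF_j(x)>-(2^R-1)\varepsilon$.
\item[(c)] If~\eqref{eq:system} is infeasible, some $\lambda\in[1,2^R]^{m+1}$ satisfies $\sum_j\lambda_jF_j(x)>0$ for all $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply the preceding bound to the set of $t$ for which~\eqref{eq:system} has a solution with $|x|^2\le t$. This gives an $\ell_1$ for which (a) holds. If~\eqref{eq:system} is infeasible, the minimum of $\max_{0\le j\le m}f_j$ is attained and positive, because $f_0$ is coercive. It is the boundary point of the set of $t$ for which $f_j(x)\le t$ has a common solution. A second application gives an $\ell_2>E$ for which this minimum is at least $2\varepsilon$.

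Let $v=\sum_j\nabla F_j(0)$. Convexity gives
$$
\sum_jF_j(x)\ge\sum_jF_j(0)+v\cdot x+|x|^2\ge\sum_jF_j(0)-|v|^2/4.
$$
Thus (b) holds with $R=O(N+\ell_1+\ell_2)$.

In the infeasible case, the strict inequalities $F_j(x)<\varepsilon$ have no common solution. By the theorem of the alternative for convex inequalities~\cite[Theorem~21.1]{Rockafellar}, some probability vector $\lambda^0$ satisfies $\sum_j\lambda_j^0F_j\ge\varepsilon$ everywhere. By (b), the vector $\lambda=\one+(2^R-1)\lambda^0$ proves (c).
\end{proof}

\subsubsection{Search with one excluded index}

The following statement is purely combinatorial.

\begin{theorem}\label{thm:search}
Let $m\ge2$ and $R\ge1$ be integers. There is a deterministic algorithm that asks queries $p\in\{0,\ldots,R\lceil\log m\rceil\}^m$ and receives an arbitrary index $i\in[m]$ in answer to each. It runs in $(m\log(2R))^{O(\log m)}$ bit operations. For every $a\in\{0,\ldots,R\}^m$, some query $p$ and its answer $i$ satisfy
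$$
a_i-p_i=\max_j(a_j-p_j).
$$
\end{theorem}

The algorithm is the call $\textsc{Rank}(\lceil\log m\rceil,0)$ of Algorithm~\ref{alg:rank}. A call with base vector $u$ uses the parameters
$$
\bar R=|u|_\infty+R,\qquad k=\lceil\log(256m^2)\rceil,\qquad q=\frac1{16m}.
$$
An \emph{expert} is a list $e=((j_1,b_1),\ldots,(j_k,b_k))$ with $j_l\in[m]$ and $b_l\in\{0,\ldots,\bar R\}$. Its utility at an integer vector $y$ is
$$
U_e(y)=\max\{0,\ b_1-y_{j_1},\ \ldots,\ b_k-y_{j_k}\}.
$$
The expert \emph{bids on $i$} at $y$ if $j_l=i$ and $b_l-y_i=U_e(y)$ for some $l$. Let $Z$ be $m$ plus the number of experts, and put $r=256m^2\lceil\log Z\rceil$. Each call has its own weights, budgets, and marks.

\begin{algorithm}[H]
\caption{The recursive search $\textsc{Rank}(h,u)$}\label{alg:rank}
\small
\begin{algorithmic}[1]
\Require A height $h\ge0$ and a nonnegative integer vector $u$
\Ensure An index in $[m]$
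\State If $h=0$, query $u$ and \Return the answer
\State Give every expert the weight $\omega_e=1$ and every index the budget $w_j=1$
\For{$r$ rounds}
  \State Choose an integer vector $y\ge u$ minimizing $\Phi(y)=\sum_e\omega_eU_e(y)+\sum_jw_jy_j$
  \State $i\gets\Call{Rank}{h-1,y}$
  \State Multiply $\omega_e$ by $1+q$ for every expert with $U_e(y)>0$ that does not bid on $i$
  \State Multiply $w_j$ by $1-q$ for every $j\ne i$
  \If{$y_i>u_i$}
    \State Halve the weight of every expert that bids on $i$, and multiply $w_i$ by $3/2$
  \Else
    \State Give $i$ one mark
  \EndIf
\EndFor
\State \Return an index with the most marks
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:search}]
Suppose that $a\in\{0,\ldots,R\}^m$ is such that no answer maximizes $a_j-p_j$. We prove by induction on $h$ that the output $i^*$ of every call $\textsc{Rank}(h,u)$ satisfies
\begin{equation}\label{eq:rank}
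\bigl|\{j:a_j-u_j>a_{i^*}-u_{i^*}\}\bigr|\ge2^h.
\end{equation}
For $h=\lceil\log m\rceil$ this is impossible, which proves the guarantee. For $h=0$ it is the assumption on $a$. Let $h\ge1$.

\paragraph{Total weight.}
Say that an expert \emph{wins} a round if its weight is multiplied by $1+q$. Raise every coordinate of $y$ other than $y_i$ by one. By integrality, the utility of each winner drops by one, and no utility increases. Since $y$ minimizes $\Phi$, the winners have total weight at most $\sum_{j\ne i}w_j$.

If $y_i>u_i$, we may instead lower $y_i$ by one. This raises the utility of each bidder on $i$ by one and changes no other utility. So these bidders have total weight at least $w_i$. The two inequalities show that $\sum_e\omega_e+\sum_jw_j$ never increases. Every weight and every budget is therefore at most $Z$.

\paragraph{The output has many marks.}
Some index $i$ is returned by at least $r/m$ recursive calls. If $y_i>u_i$ in at least $r/(2m)$ of these rounds, then its final budget satisfies
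$$
\ln w_i\ge\frac r{2m}\ln\frac32-2qr\ge\frac r{13m}>\ln Z,
$$
which is impossible. Hence $i$ has at least $r/(2m)$ marks, and so does $i^*$.

\paragraph{The output has many indices above it.}
Let $J$ be the set in~\eqref{eq:rank}, and assume that $|J|<2^h$. Put $b=a-(a_{i^*}-u_{i^*})\one$. Then $b_{i^*}=u_{i^*}$ and $J=\{j:b_j>u_j\}$. Moreover, $0\le b_j\le\bar R$ for $j\in J$.

Call a round \emph{active} if its vector $y$ and index $i$ satisfy $b_i\ge y_i$. Every round that marks $i^*$ is active. In an active round, the induction hypothesis gives at least $2^{h-1}>|J|/2$ indices $j$ with
$$
b_j-y_j>b_i-y_i\ge0.
$$
All of them lie in $J$, because $y\ge u$. In particular, $J$ is nonempty.

Choose $j_1,\ldots,j_k$ independently and uniformly from $J$, and consider the expert with entries $(j_l,b_{j_l})$. In an active round it contains one of the indices just found with probability at least $1-2^{-k}$, and then it wins. In an inactive round it does not bid on $i$. Thus its weight is halved with probability at most $2^{-k}$ in every round. The expected natural logarithm of its final weight is at least
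$$
\frac r{2m}\cdot\frac12\cdot\frac q2-r2^{-k}\ge\frac r{256m^2}>\ln Z.
$$
This contradiction proves~\eqref{eq:rank}.

\paragraph{Bit implementation.}
Every minimizer satisfies $y\le\bar R\one$, since budgets are positive and increasing a coordinate beyond $\bar R$ changes no utility. Each level of the recursion therefore adds at most $R$ to the largest coordinate. This gives the stated range of the queries and $r=\poly(m,\log(2R))$.

To evaluate $\Phi$, we group experts into cells and sum by eliminating variables, as is done for lists of constant length in~\cite{OpenAI,LXF}. Fix $(j_1,\ldots,j_k)$. Consider the signs of the forms $b_l-y_{j_l}$ and of their pairwise differences, at the earlier minimizers and at the evaluation point. These are $O(rk^2)$ affine forms in $k$ variables, so they have $(rk)^{O(k)}$ sign patterns. Each pattern is a system of integer bounds on variables and on differences. The feasible patterns can be listed incrementally by shortest-path computations. On each cell the weight is constant and the utility is affine.

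To sum a polynomial over the integer points of a cell, branch on the tightest lower bound and the tightest upper bound for the last variable, breaking ties in a fixed order, and require that the resulting range be nonempty. There are $O(k^2)$ branches, and each imposes constraints of the same kind on the other variables. The power-sum formulas remove the last variable and raise the degree by at most one. After $k$ eliminations there are $k^{O(k)}$ terms. Weights have $O(r\log m)$ bits, so one evaluation of $\Phi$ takes $(mr)^{O(k)}$ bit operations.

Finally, $\Phi$ is $\mathrm L^\natural$-convex, that is, $(y_0,y)\mapsto\Phi(y-y_0\one)$ is submodular. Indeed,
$$
U_e(y-y_0\one)=y_0+\max\{-y_0,\ b_1-y_{j_1},\ \ldots,\ b_k-y_{j_k}\},
$$
and a maximum of nonincreasing functions of single coordinates is submodular. An $\mathrm L^\natural$-convex function can be minimized over the integer box $[u,\bar R\one]$ with a number of evaluations and operations polynomial in $m$ and $\log(2\bar R)$~\cite[Section~10.3]{Murota}. The recursion has $r^{O(\log m)}$ rounds in total, which gives the time bound.
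\end{proof}

\subsection{Description of the main algorithm}

Algorithm~\ref{alg:main} answers the queries of the search by computing deep pairs. Theorems~\ref{thm:deep} and~\ref{thm:search} are applied to the $m+1$ indices $0,\ldots,m$.

\begin{algorithm}[H]
\caption{Exact feasibility of convex polynomial inequalities}\label{alg:main}
\small
\begin{algorithmic}[1]
\Require Convex polynomials $f_1,\ldots,f_m$ and an accuracy parameter $E\ge1$
\Ensure Whether~\eqref{eq:system} is feasible
\State Compute $\ell_1,\ell_2,R$ and $F_0,\ldots,F_m$ as in Lemma~\ref{lem:alternative}
\State $L\gets R\lceil\log(m+1)\rceil+\ell_1+\ell_2+N$
\For{each query $p$ of the search in Theorem~\ref{thm:search}}
  \State Run Algorithm~\ref{alg:deep} on $L$ and the tuple $g=(2^{p_j}F_j)_{0\le j\le m}$
  \State If it fails, \Return ``infeasible''
  \State Otherwise, let $(y,i)$ be its output and answer the query with $i$
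\EndFor
\State \Return ``feasible''
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run Algorithm~\ref{alg:main} with $E=1$. Every tuple passed to Algorithm~\ref{alg:deep} is $2^L$-bounded. If~\eqref{eq:system} is feasible, Lemma~\ref{lem:alternative}(a) gives $g(x^*)\le-2^{-L}\one$. By Theorem~\ref{thm:deep} no call fails, so the output is correct.

Conversely, suppose that no call fails, and let $Y$ be the set of points returned. We claim that
\begin{equation}\label{eq:cover}
\text{for every }\lambda\in[1,2^R]^{m+1}\text{ there is }y\in Y\text{ with }\sum_j\lambda_jF_j(y)\le0.
\end{equation}
Put $a_j=\lfloor\log\lambda_j\rfloor$. By Theorem~\ref{thm:search}, some query $p$ has a deep pair $(y,i)$ such that $i$ maximizes $a_j-p_j$. The numbers $\sigma_j=\lambda_j2^{-p_j}$ then satisfy $\sigma_j\le2\sigma_i$. Since the pair is deep,
$$
\sum_j\lambda_jF_j(y)=\sum_j\sigma_jg_j(y)\le-\sigma_i|g_i(y)|+m\cdot2\sigma_i\cdot\frac{|g_i(y)|}{2(m+1)}\le0.
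$$
This proves~\eqref{eq:cover}. By Lemma~\ref{lem:alternative}(c), the system is feasible.

Both $\log R$ and $\log L$ are polynomial in $N$, and all required powers of two are obtained by repeated squaring. The search takes $N^{O(\log(m+1))}$ operations, and each answer takes $\poly(N,1/\gamma)$. Since $2^{\min\{n,D\}}\le\nu\le N$ and $D\le N$, we have $1/\gamma\le N^{\log N}$. This gives the operation count.

For the last assertion, store each rational number as a pair of straight-line programs for its numerator and denominator, as in~\cite{ABKM}. An arithmetic operation appends a constant number of instructions, and a comparison takes a constant number of PosSLP queries.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:point}]
Run Algorithm~\ref{alg:main} with the given $E$. Now $\log R$ and $\log L$ are polynomial in $N+\log E$, so the run takes $(N+\log E)^{O(\log N)}$ operations. Apply~\eqref{eq:cover} to the vectors $\one+(2^R-1)\lambda^0$, where $\lambda^0$ ranges over all probability vectors. By the minimax theorem, there is a probability vector $\pi$ on $Y$ such that $\bar F=\sum_y\pi_yF(y)$ satisfies
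$$
\sum_j\bar F_j+(2^R-1)\max_j\bar F_j\le0.
$$
Lemma~\ref{lem:alternative}(b) gives $\bar F\le\varepsilon\one$. Finding a probability vector with this last property is a linear feasibility problem in $|Y|$ variables. By~\cite{OpenAI}, it is solved in a number of operations polynomial in its dimensions. By convexity, the point $x=\sum_y\pi_yy$ satisfies $f_j(x)\le2\varepsilon\le2^{-E}$ for every $j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AOPT}
A. A. Ahmadi, A. Olshevsky, P. A. Parrilo, and J. N. Tsitsiklis.
\newblock NP-hardness of deciding convexity of quartic polynomials and related problems.
\newblock \emph{Mathematical Programming}, 137, 453--476, 2013.

\bibitem{ABKM}
E. Allender, P. B\"urgisser, J. Kjeldgaard-Pedersen, and P. B. Miltersen.
\newblock On the complexity of numerical analysis.
\newblock \emph{SIAM Journal on Computing}, 38(5), 1987--2006, 2009.

\bibitem{Barvinok}
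A. I. Barvinok.
\newblock Feasibility testing for systems of real quadratic equations.
\newblock \emph{Discrete \& Computational Geometry}, 10, 1--13, 1993.

\bibitem{BPR}
S. Basu, R. Pollack, and M.-F. Roy.
\newblock \emph{Algorithms in Real Algebraic Geometry}.
\newblock Springer, second edition, 2006.

\bibitem{BK}
E. G. Belousov and D. Klatte.
\newblock A Frank--Wolfe type theorem for convex polynomial programs.
\newblock \emph{Computational Optimization and Applications}, 22, 37--48, 2002.

\bibitem{Chubanov}
S. Chubanov.
\newblock A polynomial projection algorithm for linear feasibility problems.
\newblock \emph{Mathematical Programming}, 153, 687--713, 2015.

\bibitem{CP}
M. B. Cohen and R. Peng.
\newblock $\ell_p$ row sampling by Lewis weights.
\newblock In \emph{STOC 2015}, 183--192, 2015.

\bibitem{Fearnley}
J. Fearnley.
\newblock How OpenAI solved the $L_\infty$-norm contraction problem in polynomial time.
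\newblock \emph{arXiv:2612.02217}, 2026.

\bibitem{GP}
D. Grigoriev and D. V. Pasechnik.
\newblock Polynomial-time computing over quadratic maps I: sampling in real algebraic sets.
\newblock \emph{Computational Complexity}, 14, 20--52, 2005.

\bibitem{GLS}
M. Gr\"otschel, L. Lov\'asz, and A. Schrijver.
\newblock \emph{Geometric Algorithms and Combinatorial Optimization}.
\newblock Springer, second edition, 1993.

\bibitem{KTK}
M. K. Kozlov, S. P. Tarasov, and L. G. Khachiyan.
\newblock The polynomial solvability of convex quadratic programming.
\newblock \emph{USSR Computational Mathematics and Mathematical Physics}, 20(5), 223--228, 1980.

\bibitem{LXF}
T. Lu, H. Xiao, and Q. Fang.
\newblock A polynomial algorithm for stochastic mean-payoff games with a fixed number of random positions.
\newblock \emph{arXiv:2611.35463}, 2026.

\bibitem{Macbeath}
A. M. Macbeath.
\newblock A theorem on non-homogeneous lattices.
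\newblock \emph{Annals of Mathematics}, 56, 269--293, 1952.

\bibitem{Meiburg}
A. Meiburg.
\newblock $\exists\mathbb R\subseteq\mathsf{CH}$.
\newblock \emph{arXiv:2610.10514}, 2026.

\bibitem{Murota}
K. Murota.
\newblock \emph{Discrete Convex Analysis}.
\newblock SIAM, 2003.

\bibitem{OpenAI}
OpenAI.
\newblock Strongly polynomial linear programming.
\newblock Preprint, November 24, 2026. \url{https://github.com/openai/math}.

\bibitem{PT}
G. Pataki and A. Touzov.
\newblock How do exponential size solutions arise in semidefinite programming?
\newblock \emph{SIAM Journal on Optimization}, 34(1), 2024.

\bibitem{PK}
L. Porkolab and L. Khachiyan.
\newblock On the complexity of semidefinite programs.
\newblock \emph{Journal of Global Optimization}, 10, 351--365, 1997.

\bibitem{Ramana}
M. V. Ramana.
\newblock An exact duality theory for semidefinite programming and its complexity implications.
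\newblock \emph{Mathematical Programming}, 77, 129--162, 1997.

\bibitem{Renegar}
J. Renegar.
\newblock On the computational complexity and geometry of the first-order theory of the reals, Part I.
\newblock \emph{Journal of Symbolic Computation}, 13(3), 255--299, 1992.

\bibitem{Rockafellar}
R. T. Rockafellar.
\newblock \emph{Convex Analysis}.
\newblock Princeton University Press, 1970.

\bibitem{Saito}
K. Saito.
\newblock Quasihomogene isolierte Singularit\"aten von Hyperfl\"achen.
\newblock \emph{Inventiones Mathematicae}, 14, 123--142, 1971.

\bibitem{Schroeder}
E. Schr\"oder.
\newblock Ueber unendlich viele Algorithmen zur Aufl\"osung der Gleichungen.
\newblock \emph{Mathematische Annalen}, 2, 317--365, 1870.

\bibitem{SSW}
L. Slot, D. Steurer, and M. Wiedmer.
\newblock Hesse's redemption: efficient convex polynomial programming.
\newblock \emph{arXiv:2511.03440}, 2025.

\bibitem{SF}
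A. Soleymani and G. Farina.
\newblock A quasipolynomial algorithm for $\ell_\infty$ contractions.
\newblock \emph{arXiv:2610.30122}, 2026.

\bibitem{TV}
S. P. Tarasov and M. N. Vyalyi.
\newblock Semidefinite programming and arithmetic circuit evaluation.
\newblock \emph{Discrete Applied Mathematics}, 156(11), 2070--2078, 2008.

\end{thebibliography}
\end{document}
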